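\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\newcommand{\dist}{\mathsf{dist}}

\begin{document}

\title{Faster Algorithms for the $k$ Shortest Simple Paths in\\ Undirected Graphs and the $k$ Best Assignments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given an undirected graph $G=(V,E,w)$ with $n$ vertices, $m$ edges and nonnegative weights, two terminals $s,t\in V$ and an integer $k$, the $k$ shortest simple paths problem asks for the $k$ lightest $st$-paths that repeat no vertex.

The best known runtime is $O(k(m+n\log n))$, from the algorithm of Katoh, Ibaraki and Mine [Networks 1982], which spends a shortest path computation on every path. If vertices may repeat, Eppstein [SICOMP 1998] showed that one such computation serves all $k$ paths. Whether the same is possible for simple paths has remained open.

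Our main result is a deterministic algorithm that lists the $k$ shortest simple paths $\rho_1,\dots,\rho_k$ in time $\tilde O(m+\sum_i|\rho_i|)$, where $|\rho_i|$ is the number of edges of $\rho_i$. This is the size of the input plus the size of the output, so it is optimal up to logarithmic factors. If the paths may be stored implicitly, the runtime is also at most $\tilde O(m+k^2)$. As a second result, we compute the $k$ best perfect matchings of a weighted bipartite graph in randomized time $\tilde O(mn+kn^2)$, improving the classical $O(kn^3)$ bound for ranking assignments. Both algorithms resemble the way Chechik and Zhang [ICALP 2024] confine replacement path subproblems to small subgraphs.
\end{abstract}

\section{Introduction}

In the $k$ shortest paths problem, we want a ranked list of routes between two vertices. Formally, let $G=(V,E,w)$ be a graph with $n$ vertices, $m$ edges and nonnegative weights, and fix $s,t\in V$. The task is to output $k$ distinct paths from $s$ to $t$ such that no other path is lighter than any of them.

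The version in which paths may repeat vertices is well understood. Eppstein \cite{Epp98} computes an implicit representation of the answer in time $O(m+n\log n+k)$, after which each path is printed in time proportional to its length. For simple paths, the classical method of Yen and Lawler \cite{Yen71,Law72} partitions the paths by their prefixes and solves a shortest path problem for every part. In directed graphs a large cost is to be expected, because finding the second shortest simple path is already subcubic equivalent to all-pairs shortest paths \cite{VW18}.

In undirected graphs the second shortest simple path can be found in near-linear time. Katoh, Ibaraki and Mine \cite{KIM82} turned this into an algorithm for $k$ paths, whose runtime with Fibonacci heaps is $O(k(m+n\log n))$. To our knowledge, this bound has not been improved polynomially in general graphs; see \cite{Epp14,EK17}.

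This leaves a gap, which Eppstein and Kurz \cite{EK17} point out: each simple path costs a pass over the whole graph, while each unrestricted path is nearly free. There is a similar gap with unranked listing. All simple $st$-paths of an undirected graph can be listed in time linear in the input and output \cite{BFG13}, but once only paths below a given weight are wanted, the known algorithm again runs a shortest path computation per path \cite{RSS14}. The question is whether a term of the form $km$ is necessary.

\subsection{Our results}

We show that it is not. Let $|\rho|$ denote the number of edges of a path $\rho$. When there are fewer than $k$ solutions, our algorithms return all of them.

\begin{theorem}\label{thm:paths}
Given a connected undirected graph $G=(V,E,w)$ with nonnegative real weights, vertices $s\neq t$ and an integer $k$, the $k$ shortest simple $st$-paths $\rho_1,\dots,\rho_k$ can be listed deterministically in time
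$$\tilde O\Big(m+\sum_i|\rho_i|\Big)\le \tilde O(m+kn).$$
Their weights, together with a representation from which any $\rho_i$ can be printed in time $O(|\rho_i|)$, can be computed in time $\tilde O\big(m+\sum_i\min\{|\rho_i|,k\}\big)\le\tilde O(m+k^2)$.
\end{theorem}

This settles the complexity of listing the paths up to logarithmic factors. The $\tilde O(m)$ term is spent on a preprocessing step that depends on only one terminal, so it can be shared between many pairs.

\begin{corollary}\label{cor:single}
In the representation of Theorem \ref{thm:paths}, the $k$ shortest simple paths from one vertex to every other vertex can be computed in time $\tilde O(m+nk\min\{k,n\})$, and those between all pairs in time $\tilde O(mn+n^2k\min\{k,n\})$.
\end{corollary}

Our second result concerns another classical application of the partition method, the ranking of assignments. Here the input is a bipartite graph with $n$ vertices on each side, and we want its $k$ lightest perfect matchings. The problem goes back to Murty \cite{Mur68}, and the standard bound is $O(kn^3)$ \cite{Law72,CH87}. Each matching costs about one all-pairs shortest paths computation, so the recent truly subcubic algorithms \cite{AV26} lower the cost per matching only to slightly below $n^3$. We lower it to $\tilde O(n^2)$.

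\begin{theorem}\label{thm:matchings}
Given a bipartite graph with $n$ vertices on each side, $m\ge n$ edges and integer weights from $\{-W,\dots,W\}$, its $k$ lightest perfect matchings can be computed with high probability in time $\tilde O(mn+kn^2)$.
\end{theorem}

We do not obtain time $\tilde O(m+k)$ for implicitly represented paths, or time $\tilde O(mn+kn)$ for matchings. Both remain open.

\subsection{Other related works}

For directed graphs, the $k$ shortest simple paths problem has been studied with general weights \cite{GL09}, without weights \cite{RZ12,HT26}, with approximation \cite{Ber10}, and for all pairs \cite{AR16}. In graphs of bounded treewidth, logarithmic time per path is possible \cite{EK17}. Shrinking the graph to $O(k)$ edges before ranking was used for spanning trees in \cite{Epp92}, and charging the size of a subproblem to its number of solutions is a standard device in unranked enumeration \cite{BFG13,Uno15}.

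\subsection{Near-linear time algorithm for undirected graphs}

Our approach resembles the algorithm of Chechik and Zhang \cite{CZ24} for dual-failure replacement paths. They also face many subproblems, each too expensive to solve in the whole graph. Using truncated Dijkstra searches with pruning, they give every subproblem its own subgraph containing all of its short detours. An exchange argument bounds the total size of these subgraphs: if the detours of two distant subproblems met, they could be spliced into a path that is too short to exist. Long detours are caught separately by random pivots.

\subsubsection{Confining one subproblem}

In a ranking problem the subgraphs cannot be disjoint, since all $k$ paths may share an edge. We also use an exchange argument, with a different conclusion. Splicing a detour into a known path gives a light path that does exist, and that path counts towards $k$.

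We start from a shortest $st$-path and add detours in increasing order of the weight of the spliced path. Each detour consists of one edge outside a shortest path tree, extended along the tree on both sides. After $i$ detours, the explored subgraph contains $i+1$ light paths, and every path that leaves it is at least as heavy as these. Suppressing vertices of degree two turns it into a sketch graph with $O(i+1)$ edges.

This search is a variant of the algorithm of Suurballe and Tarjan \cite{ST84} for shortest pairs of disjoint paths. We reorder it so that it can be truncated, and we give a direct proof for undirected graphs.

\subsubsection{Pruning all subproblems together}

A single sketch is not enough, because it may have $\Theta(k)$ edges and contain far more than $k$ paths. So we partition the paths by prefixes and sketch again after every split.

All subproblems advance in synchronized rounds. In each round, every subproblem offers the weights found by its search, and only the $k$ smallest offers overall are kept. Each kept offer is backed by a different path, so all sketches together have $O(k)$ edges. In fact their total size is proportional to the number of output paths that have not yet been isolated. A path $\rho$ is isolated after $\tilde O(|\rho|)$ rounds, which gives the runtime.

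\subsection{Faster algorithm for assignments}

For matchings we use the same rounds, but one offer may now contribute $n$ edges to a subgraph. Here we branch on random pivot vertices, similar to those that catch long detours in \cite{CZ24}. After $j$ pivots, two top matchings that have not been separated differ in only $\tilde O(n/j)$ vertices, because a longer difference would have been hit. All subgraphs then have $\tilde O(kn/j)$ edges in total and are processed in time $\tilde O(kn^2/j)$. The sum over $j$ is harmonic.

\subsection{Organization}

Section \ref{sec:sketch} constructs the sketch graph of one subproblem. Section \ref{sec:paths} uses it to rank paths. Section \ref{sec:matchings} treats matchings and does not depend on the two sections before it.

\section{Preliminaries}

Logarithms have base $2$. The notation $\tilde O(\cdot)$ hides factors polylogarithmic in $n$ and $k$, and for matchings also in $W$. From now on, every path is simple. We write $w(\rho)$ for the weight of a path, $\circ$ for concatenation, and $\dist(u,v,H)$ for the distance in a graph $H$.

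\subsection{Undirected graphs}

Weights can be added, subtracted and compared in constant time. The input graph is simple, but the graphs we construct may have parallel edges, and two paths are distinct if their edge sets differ. To \emph{suppress} a vertex of degree two is to replace its two edges by one edge carrying their total weight.

In a rooted tree $T$, every vertex is its own ancestor, and $T[u,v]$ is the tree path between $u$ and $v$. A tree path is \emph{vertical} if one endpoint is an ancestor of the other.

\begin{lemma}[\cite{ST83}]\label{lem:hld}
The vertices of an $n$-vertex rooted tree can be partitioned in linear time into vertical paths, called chains, such that the ancestors of any vertex meet $O(\log n)$ chains. These chains, and the lowest common ancestor of any two vertices, can then be found in time $O(\log n)$.
\end{lemma}

We also use the standard compression of a tree to a vertex set $X$ that contains the root. Let $X^+$ consist of $X$ and all lowest common ancestors of pairs in $X$. Then $|X^+|\le 2|X|$, and $X^+$ is obtained by sorting $X$ in preorder and adding the lowest common ancestors of consecutive vertices. Once $X^+$ is sorted in preorder, the nearest proper ancestor in $X^+$ of each non-root element is its lowest common ancestor with its predecessor. All of this takes time $\tilde O(|X|)$.

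\subsection{Bipartite graphs}

The following consequence of the Hungarian method is standard.

\begin{lemma}\label{lem:sens}
Let $H$ be a weighted bipartite graph that has a perfect matching. In time $\tilde O(|V(H)|\cdot|E(H)|)$ we can compute a lightest perfect matching $M$ and, for every edge $e$ that lies in some perfect matching, a lightest perfect matching $M_e$ containing $e$. For $e\in M$ we take $M_e=M$.
\end{lemma}
\begin{proof}
The Hungarian method \cite{FT87} computes within this time a matching $M$ and vertex potentials under which all reduced weights are nonnegative and the edges of $M$ have reduced weight zero. Direct the edges of $M$ from right to left and all other edges from left to right. A perfect matching containing $e\notin M$ differs from $M$ by disjoint directed cycles, one of which contains $e$, and it exceeds $w(M)$ by their total reduced weight. Hence $M_e$ is obtained by flipping a shortest directed cycle through $e$. One run of Dijkstra's algorithm from each vertex finds these cycles, and each $M_e$ is written down in time $O(|V(H)|)$.
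\end{proof}

\section{Sketching one subproblem}\label{sec:sketch}

In this section we consider a single graph with two terminals, and find a small subgraph that contains all of its light paths. We prove the following statement.

\begin{lemma}\label{lem:sketch}
Let $H$ be a connected undirected graph with nonnegative weights, and let $t\in V(H)$. After preprocessing in time $\tilde O(|E(H)|+1)$, for any $s\in V(H)$ we can generate, one at a time, numbers
$$\dist(s,t,H)=\lambda_0\le\lambda_1\le\dots\le\lambda_r,\qquad r\le|E(H)|.$$
They come with subgraphs $K_0\subseteq\dots\subseteq K_r$ of $H$, where $K_0$ is a shortest $st$-path. Setting $\lambda_{r+1}=\infty$, the following hold for all $0\le i\le r$.
\begin{enumerate}[(a),leftmargin=*]
\item $K_i$ contains $i+1$ distinct $st$-paths of weight at most $\lambda_i$.
\item Every $st$-path of $H$ that is not contained in $K_i$ has weight at least $\lambda_{i+1}$.
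\item In time $\tilde O(i+1)$ we can compute $\lambda_0,\dots,\lambda_i$, decide whether $i=r$, and build a graph $S_i$ with $O(i+1)$ edges that arises from $K_i$ by suppressing vertices of degree two other than $s,t$.
\end{enumerate}
\end{lemma}

Let $T$ be a shortest path tree of $H$ rooted at $t$, and let $d(v)=\dist(v,t,H)$. For vertices $p,q$, let $C(p,q)$ be the set of vertices that are an ancestor of exactly one of them. It follows from this definition that
\begin{equation}\label{eq:tri}
C(p',q)\subseteq C(p',p)\cup C(p,q)\qquad\text{for all }p,p',q.
\end{equation}
For an edge $g=\{p,q\}$, write $C(g)=C(p,q)$ and $\kappa(g)=d(p)+w(g)+d(q)$. For $u\in C(g)$, define
$$c(g,u)=\kappa(g)-2d(u).$$
If $u$ is an ancestor of $p$, then $\kappa(g)\ge 2d(p)\ge 2d(u)$. So $c(g,u)\ge0$ always holds.

\paragraph{Algorithm.} The search maintains a set of \emph{reached} vertices, each with a label $\Lambda(\cdot)$, and a set of \emph{scanned} non-tree edges.
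\begin{enumerate}[(1),leftmargin=*]
\item In step $0$, set $\lambda_0=d(s)$. All ancestors of $s$ become reached, with label $\lambda_0$.
\item In step $i\ge1$, consider all pairs $(g,u)$ where $g$ is an unscanned non-tree edge and $u\in C(g)$ is reached. If there is no such pair, stop. Otherwise choose a pair minimizing $\Lambda(u)+c(g,u)$, let $\lambda_i$ be this minimum, and scan $g_i=g$. Every unreached ancestor of an endpoint of $g_i$ becomes reached, with label $\lambda_i$.
\end{enumerate}
Let $K_i$ consist of the vertices reached after step $i$, the tree edges between them, and the edges $g_1,\dots,g_i$.

The reached set is always closed under taking ancestors. Moreover $\lambda_{i+1}\ge\lambda_i$, because a pair considered in step $i+1$ either was considered in step $i$ or has $\Lambda(u)=\lambda_i$.

\paragraph{Runtime.} We never write down the reached set. Call $s$ an \emph{anchor} of value $\lambda_0$, and call the endpoints of $g_j$ anchors of value $\lambda_j$. The label of a reached vertex is the smallest value of an anchor in its subtree. So each step has to minimize
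\begin{equation}\label{eq:triple}
\mathsf{value}(x)+\kappa(g)-2d(u)
\end{equation}
over all anchors $x$, unscanned non-tree edges $g$, and ancestors $u\in C(g)$ of $x$.

Apply Lemma \ref{lem:hld} to $T$, and number the vertices of each chain $v_1,v_2,\dots$ from the top. The ancestors of $x$ form prefixes $[1,\ell]$ of $O(\log n)$ chains. The set $C(g)$ is a union of at most two vertical paths, so it forms $O(\log n)$ intervals $[a,b]$ of chains. For a prefix and an interval that intersect, the best choice of $u$ is $v_b$ if $b\le\ell$, and $v_\ell$ if $a\le\ell\le b$.

During preprocessing, build two sorted lists for every dyadic interval $J$ of every chain.
\begin{itemize}[leftmargin=*]
\item The list $L^1_J$ has an entry $\kappa(g)-2d(v_b)$ for each interval $[a,b]$ of a non-tree edge $g$ with $b\in J$.
\item The list $L^2_J$ has an entry $\kappa(g)$ for each interval $[a,b]$ of a non-tree edge $g$ such that $J$ is a maximal dyadic interval inside $[a,b]$.
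\end{itemize}
Every edge has $O(\log^2n)$ entries, so the preprocessing takes near-linear time.

When an anchor $x$ is created, it \emph{activates} the following lists for each of its prefixes $[1,\ell]$. It activates $L^1_J$ with shift $\mathsf{value}(x)$ for the maximal dyadic intervals $J$ inside $[1,\ell]$. It activates $L^2_J$ with shift $\mathsf{value}(x)-2d(v_\ell)$ for all $J\ni\ell$. Each list remembers its smallest shift. By the previous paragraphs, the minimum of \eqref{eq:triple} equals the minimum of shift plus entry, taken over the entries of unscanned edges in active lists.

Keep a pointer into each active list, and keep the active lists in a heap ordered by shift plus current entry. To perform a step, inspect the top of the heap. If its edge has been scanned, advance that pointer and repeat; otherwise it is the next edge to scan. Each anchor activates $O(\log^2n)$ lists, and each scanned edge causes $O(\log^2n)$ pointer advances. Thus $i$ steps, and the test for a further step, take time $\tilde O(i+1)$. The lists are not modified, so the shifts, pointers and scan marks can be reset afterwards within the same time.

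Finally, let $X$ consist of $t$ and the at most $2i+1$ anchors. The tree edges of $K_i$ form the union of the paths from $X$ to the root, and every vertex of $K_i$ outside $X^+$ has degree two. We obtain $S_i$ by joining each non-root vertex $v\in X^+$ to its nearest proper ancestor $v'\in X^+$ with weight $d(v)-d(v')$, and adding $g_1,\dots,g_i$. This proves (c).

\paragraph{Correctness.} We begin with the exchange argument, which shows that every scanned edge is paid for by a new path.

\begin{claim}\label{clm:exchange}
For every $0\le j\le r$ there is an $st$-path $\pi_j$ in $K_j$ of weight at most $\lambda_j$ that contains all vertices first reached in step $j$. If $j\ge1$, it also contains $g_j$.
\end{claim}
\begin{proof}
We use induction on $j$, starting with $\pi_0=T[s,t]$. Let $(g_j,u)$ be the pair chosen in step $j\ge1$, and suppose that $u$ was reached in step $h<j$. Then $u$ lies on $\pi_h$, and $w(\pi_h)\le\lambda_h=\Lambda(u)$.

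Write $g_j=\{y,z\}$, where $u$ is an ancestor of $y$ but not of $z$. Let $p$ and $q$ be the lowest ancestors of $y$ and $z$, respectively, that lie on $\pi_h$. They exist because $t$ lies on $\pi_h$. The path $T[y,p]$ is inside the subtree of $u$, while no ancestor of $z$ is in that subtree. Hence
$$\gamma=T[p,y]\circ g_j\circ T[z,q]$$
is a path that meets $\pi_h$ only in its two distinct endpoints. Let $\pi_j$ be obtained from $\pi_h$ by replacing the part between $p$ and $q$ with $\gamma$, traversed in the appropriate direction. See Figure \ref{fig:exchange}.

The detour $\gamma$ has weight $\kappa(g_j)-d(p)-d(q)$, and the removed part has weight at least $d(p)-d(q)$. Since $d(p)\ge d(u)$,
$$w(\pi_j)\le w(\pi_h)+\kappa(g_j)-2d(p)\le\Lambda(u)+c(g_j,u)=\lambda_j.$$
All vertices of $\gamma$ are ancestors of $y$ or $z$, so $\pi_j$ lies in $K_j$. The vertices $p,q$ and their ancestors were reached before step $j$. So every vertex first reached in step $j$ lies on $\gamma$.
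\end{proof}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[thick,scale=0.8,dot/.style={circle,fill=black,inner sep=0pt,minimum width=5pt}]
\node[dot,label=below:$s$] (s) at (-6,0) {};
\node[dot,label=below:$p$] (p) at (-2.5,0) {};
\node[dot,label=below:$q$] (q) at (2.5,0) {};
\node[dot,label=below:$t$] (t) at (6,0) {};
\node[dot,label=above:$y$] (y) at (-1,1.8) {};
\node[dot,label=above:$z$] (z) at (1,1.8) {};
\draw (s)--(p);
\draw[dashed] (p)--(q);
\draw (q)--(t);
\draw[cyan] (p)--(y);
\draw[cyan] (z)--(q);
\draw[orange] (y)--node[above,black]{$g_j$}(z);
\end{tikzpicture}
\caption{The horizontal path is $\pi_h$. Its dashed part is replaced by the new edge $g_j$ and the two cyan tree paths. The vertices $p,q$ may appear on $\pi_h$ in either order.}
\label{fig:exchange}
\end{figure}

The path $\pi_j$ contains $g_j$, which is not in $K_{j-1}$. Therefore $\pi_0,\dots,\pi_i$ are distinct, and (a) follows.

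To prove (b), consider the moment after step $i$ and fix any real number $\theta$ with $\lambda_i\le\theta\le\lambda_{i+1}$. Extend the labels by setting $\Lambda(v)=\theta$ for every unreached $v$. Then all labels are at most $\theta$, and no vertex has a smaller label than its parent.

\begin{claim}\label{clm:labels}
Let $g$ be an edge, let $p$ be one of its endpoints, and let $u\in C(g)$. Then $\Lambda(u)+c(g,u)\ge\Lambda(p)$. If $g$ is an unscanned non-tree edge, then $\Lambda(u)+c(g,u)\ge\theta$.
\end{claim}
\begin{proof}
If $g$ is a tree edge, then $u$ is its lower endpoint, so $\Lambda(u)\ge\Lambda(p)$.

Suppose that $g$ is an unscanned non-tree edge. If $u$ is reached, then $\Lambda(u)+c(g,u)\ge\lambda_{i+1}\ge\theta$. If not, then $\Lambda(u)=\theta$. Both assertions follow.

Finally, suppose that $g=g_j$ with $j\le i$, so that $\Lambda(p)\le\lambda_j$. If $u$ was reached before step $j$, the pair $(g,u)$ was considered in that step, and $\Lambda(u)+c(g,u)\ge\lambda_j$. Otherwise $u$ was reached in step $j$, and $\Lambda(u)=\lambda_j$.
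\end{proof}

\begin{claim}\label{clm:pair}
Let $\alpha,\beta$ be vertex-disjoint paths in $H$, one starting at $s$ and the other at $t$, and let $p,q$ be their last vertices. Then there is $u\in C(p,q)$ with
$$w(\alpha)+w(\beta)\ge d(p)+d(q)+\Lambda(u)-2d(u).$$
\end{claim}
\begin{proof}
We use induction on $|\alpha|+|\beta|$. The statement is symmetric and $p\ne q$, so we may assume that $\alpha$ ends at $p$ and that $p$ is not an ancestor of $q$. Then $p\in C(p,q)$ and $p\ne t$.

If $\alpha$ has no edges, then $p=s$ and $\beta$ starts at $t$. Take $u=s$. Since $\Lambda(s)=d(s)$, the right-hand side equals $d(q)$, which is at most $w(\beta)$.

Otherwise let $g=\{p',p\}$ be the last edge of $\alpha$. Removing it and applying the inductive hypothesis gives $u'\in C(p',q)$ with
\begin{equation}\label{eq:ih}
w(\alpha)+w(\beta)\ge w(g)+d(p')+d(q)+\Lambda(u')-2d(u').
\end{equation}
By \eqref{eq:tri} there are two cases.
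\begin{itemize}[leftmargin=*]
\item $u'\in C(p,q)$. Take $u=u'$, and use $w(g)+d(p')\ge d(p)$.
\item $u'\in C(g)$. The right-hand side of \eqref{eq:ih} equals $\Lambda(u')+c(g,u')-d(p)+d(q)$. By Claim \ref{clm:labels}, this is at least $\Lambda(p)-d(p)+d(q)$. So we can take $u=p$.\qedhere
\end{itemize}
\end{proof}

Now let $\rho$ be an $st$-path that is not contained in $K_i$. We first observe that $\rho$ has an unscanned non-tree edge. This is clear if all of its vertices are reached. Otherwise, let $v$ be an unreached vertex of $\rho$. The subtree of $v$ contains only unreached vertices, so it contains neither $s$ nor $t$. Thus $\rho$ crosses the boundary of this subtree along at least two edges, and only one of them can be a tree edge. Any other one has an unreached endpoint and is unscanned.

Let $g=\{p,q\}$ be an unscanned non-tree edge of $\rho$. Removing it leaves two vertex-disjoint paths. By Claims \ref{clm:pair} and \ref{clm:labels}, for some $u\in C(g)$,
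$$w(\rho)\ge w(g)+d(p)+d(q)+\Lambda(u)-2d(u)=\Lambda(u)+c(g,u)\ge\theta.$$
This holds for every real $\theta\in[\lambda_i,\lambda_{i+1}]$, so $w(\rho)\ge\lambda_{i+1}$. In particular, no such $\rho$ exists when $i=r$. This proves (b) and completes the proof of Lemma \ref{lem:sketch}.

\section{Ranking paths in undirected graphs}\label{sec:paths}

In this section we rank the $st$-paths of $G$ by alternating between sketching and splitting. Let $k'$ be the minimum of $k$ and the number of $st$-paths. We prove the following statement.

\begin{lemma}\label{lem:rank}
After the preprocessing of Lemma \ref{lem:sketch} on $G$ and $t$, for any $s\ne t$ and any $k$ we can compute $k'$ shortest $st$-paths $\rho_1,\dots,\rho_{k'}$ in time $\tilde O\big(\sum_i\min\{|\rho_i|,k\}\big)$. They are represented so that each $\rho_i$ can be printed in time $O(|\rho_i|)$.
\end{lemma}

A \emph{subproblem} is a triple $(\sigma,v,H)$. Here $\sigma$ is a path of $G$ from $s$ to $v$. The graph $H$ contains $v$ and $t$, and it arises by suppressing vertices in a subgraph of $G$ that meets $\sigma$ only in $v$. So each edge of $H$ stands for a path of $G$. The \emph{members} of the subproblem are the paths $\sigma\circ\rho$, where $\rho$ is a $vt$-path of $H$, viewed as $st$-paths of $G$.

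We maintain a collection of subproblems with pairwise disjoint sets of members. Each of them is \emph{open} or \emph{finished}, and a finished subproblem has exactly one member. Initially there is a single open subproblem, in which $\sigma$ has no edges, $v=s$ and $H=G$.

\paragraph{Algorithm.} Repeat the following round until no subproblem is open.
\begin{enumerate}[(1),leftmargin=*]
\item \textbf{Search.} For each open subproblem $(\sigma,v,H)$, discard it if $v$ and $t$ are disconnected in $H$. Otherwise apply Lemma \ref{lem:sketch} to their component, with source $v$, and generate $\lambda_0,\dots,\lambda_{\min\{r,k-1\}}$. The numbers $w(\sigma)+\lambda_j$ are the \emph{offers} of this subproblem. A finished subproblem has one offer, the weight of its member.

\item \textbf{Prune.} Keep the $k$ smallest offers of the whole collection, or all offers if there are fewer. Break ties so that the kept offers of each subproblem are a prefix of its sequence. Discard every subproblem without a kept offer. In an open subproblem with $i+1$ kept offers, replace $H$ by $S_i$, and declare the subproblem finished if $i=0$.

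\item \textbf{Split.} Consider each subproblem $(\sigma,v,H)$ that is still open. It has at least two members, so $v\ne t$.
\begin{enumerate}[(a),leftmargin=*]
\item If $v$ has a single incident edge $e=\{v,v'\}$, replace the subproblem by $(\sigma\circ e,v',H\setminus\{v\})$.
\item Otherwise divide the edges incident to $v$ into two sets $E_1,E_2$ whose sizes differ by at most one. Replace the subproblem by $(\sigma,v,H\setminus E_1)$ and $(\sigma,v,H\setminus E_2)$.
\end{enumerate}
\end{enumerate}
The output consists of the members of the finished subproblems, sorted by weight.

\paragraph{Correctness.} Every $vt$-path uses exactly one edge incident to $v$. So Step (3) only partitions the members of a subproblem, and members can be lost only in Step (2).

\begin{claim}\label{clm:invariant}
At all times, the $k'$ smallest weights of members are the $k'$ smallest weights of $st$-paths in $G$, counted with multiplicity.
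\end{claim}
\begin{proof}
This holds initially. Consider one execution of Step (2). If there are fewer than $k$ offers, then every search ran to its end and all offers are kept. By Lemma \ref{lem:sketch}(b), no member is lost.

Otherwise exactly $k$ offers are kept; let $\theta$ be the largest. By Lemma \ref{lem:sketch}(a) and the disjointness of the subproblems, at least $k$ members of weight at most $\theta$ survive. It remains to show that every lost member has weight at least $\theta$.

The members of a discarded subproblem weigh at least its first offer, which was not kept and is therefore at least $\theta$. Now take an open subproblem with $i+1$ kept offers. By Lemma \ref{lem:sketch}(b), its lost members weigh at least $w(\sigma)+\lambda_{i+1}$. If $i<k-1$, this number is infinite or is an offer that was not kept. If $i=k-1$, all kept offers belong to this subproblem, so $w(\sigma)+\lambda_{i+1}\ge w(\sigma)+\lambda_i=\theta$.
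\end{proof}

After Step (2) there are at most $k$ subproblems. Hence, once all of them are finished, their members are $k'$ shortest paths. Termination follows from the next claim.

\paragraph{Runtime.} We bound the number of rounds spent on one path, and then charge the cost of each round to the output paths.

\begin{claim}\label{clm:rounds}
Any $st$-path $\rho$ is a member of an open subproblem in only $O(\min\{|\rho|\log n,k\})$ rounds.
\end{claim}
\begin{proof}
Follow the subproblem that has $\rho$ as a member. After the first execution of Step (2), its graph has $O(k)$ edges. Step (2) never increases the number of edges, and Step (3) decreases it. So there are $O(k)$ rounds.

For the other bound, note that the degree of $v$ is always less than $n$. While $v$ stays the same, Step (2) does not increase this degree, and Step (3)(b) halves it, rounding up. So Step (3)(a) occurs at least once in every $\lceil\log n\rceil+1$ rounds. It extends $\sigma$, which is a prefix of $\rho$.
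\end{proof}

\begin{claim}\label{clm:charge}
After any execution of Step (2), let $y$ be the number of output paths that are members of open subproblems. Then the graphs of the open subproblems have $O(y)$ edges in total.
\end{claim}
\begin{proof}
Let $f$ be the number of finished subproblems, and let $x$ be the number of kept offers of open subproblems. By Lemma \ref{lem:sketch}(c), the graphs have $O(x)$ edges in total.

At most $k$ offers are kept, and by Lemma \ref{lem:sketch}(a) there are at least $f+x$ distinct members. So $f+x\le k'$. On the other hand, members are never gained, so each of the $k'$ output paths is currently a member. At most $f$ of them are in finished subproblems. So $k'\le f+y$, and $x\le y$.
\end{proof}

Steps (1) and (2) of the first round use the given preprocessing and take time $\tilde O(k')$. Everything from one Step (3) to the end of the next Step (2) takes time near-linear in the total size of the open graphs, including their preprocessing. To achieve this in Step (2), store the offers of finished subproblems in a max-heap that is carried from round to round. Insert the new offers, delete the largest until at most $k$ remain, and then take out those of subproblems that stay open. Each deletion is charged to an insertion.

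By Claim \ref{clm:charge}, each later round thus costs $\tilde O(1)$ amortized time per output path that is still in an open subproblem. By Claim \ref{clm:rounds}, the total is $\tilde O(\sum_i\min\{|\rho_i|,k\})$.

It remains to describe the representation. A prefix $\sigma$ is stored by its weight, its last sketch edge and a pointer to the preceding prefix. Non-tree edges of a sketch, and sketch edges that stand for a single tree edge, are the same objects as in the previous graph. Every other sketch edge points to the endpoints of its vertical path in the tree from which it was made, and we retain all these trees. Following parent pointers unfolds such an edge into at least two edges, in time proportional to their number. Unfolding recursively therefore prints $\rho_i$ in time $O(|\rho_i|)$. This proves Lemma \ref{lem:rank}.

\subsection*{Proof of Theorem \ref{thm:paths} and Corollary \ref{cor:single}}

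The theorem follows by preprocessing in time $\tilde O(m)$, applying Lemma \ref{lem:rank}, and printing the paths if they are wanted explicitly. For the corollary, let $t$ be the common endpoint, preprocess once, and apply Lemma \ref{lem:rank} for every $s\ne t$. As $G$ is undirected, this also gives the paths that start at $t$. Repeating for every $t$ gives the all-pairs bound.

\section{Ranking perfect matchings}\label{sec:matchings}

In this section, $G$ is a bipartite graph with $n$ vertices on each side. We may assume that it has a perfect matching. Two perfect matchings \emph{differ} at a left vertex if they give it different partners.

We first separate the answer from the other matchings, using a perturbation in the style of \cite{MVV87}. Let $R=m(k+1)^2n^2$, and replace each weight $w(e)$ by $nR\cdot w(e)+r(e)$, where the $r(e)$ are independent and uniform in $\{0,\dots,R-1\}$. This preserves every strict inequality between the weights of perfect matchings, and the new weights have $\tilde O(1)$ bits. From now on $w$ denotes the new weights.

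\begin{claim}\label{clm:isolate}
With probability at least $1-n^{-2}$, the $k$-th and $(k+1)$-st lightest perfect matchings, if they exist, have different weights.
\end{claim}
\begin{proof}
Suppose that they tie, and let $e$ be an edge contained in exactly one of them. Then $w(e)=b-a$, where $b$ is among the $k+1$ smallest weights of perfect matchings avoiding $e$, and $a$ is among the $k+1$ smallest values of $w(M\setminus\{e\})$ over perfect matchings $M\ni e$. These two lists do not depend on $r(e)$. So for a fixed $e$ the probability is at most $(k+1)^2/R$, and a union bound over the edges finishes the proof.
\end{proof}

Assume that this event holds. Let $\mathcal M$ be the set of the $k$ lightest perfect matchings, or of all of them if there are fewer. Every perfect matching outside $\mathcal M$ is strictly heavier than all those inside.

Next, take a uniformly random ordering $x_1,\dots,x_n$ of the left vertices, independent of the weights. These are our pivots. Define
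$$h_j=\lceil 8n\ln(2nk)/j\rceil.$$

\begin{claim}\label{clm:pivots}
With probability at least $1-n^{-2}$, the following holds for every $j$. Any two matchings in $\mathcal M$ that agree at $x_1,\dots,x_{j-1}$ differ at no more than $h_j$ left vertices.
\end{claim}
\begin{proof}
This is trivial if $h_j\ge n$, which includes $j=1$. For $j\ge2$, a fixed set of more than $h_j$ left vertices avoids the first $j-1\ge j/2$ pivots with probability at most $e^{-(j-1)h_j/n}\le(2nk)^{-4}$. Take a union bound over $n$ values of $j$ and at most $k^2$ pairs.
\end{proof}

A \emph{subproblem} is now a pair $(F,H)$, where $F$ is a matching of $G$ and $H$ is a subgraph of $G$ on the vertices not covered by $F$. Its \emph{members} are the unions of $F$ with a perfect matching of $H$. We start with the single subproblem $(\emptyset,G)$.

\paragraph{Algorithm.} There are $n$ stages. Stage $j$ consists of $\lceil\log n\rceil+1$ rounds of the following form.
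\begin{enumerate}[(1),leftmargin=*]
\item \textbf{Search.} For each subproblem $(F,H)$, apply Lemma \ref{lem:sens} to $H$. Its \emph{offers} are $F\cup M$ and the matchings $F\cup M_e$ for which $M_e$ differs from $M$ at no more than $h_j$ left vertices. Repetitions are removed.

\item \textbf{Prune.} Keep the $k$ lightest offers of the whole collection, or all offers if there are fewer. Within a subproblem, break ties in favor of $F\cup M$. Discard every subproblem without a kept offer. In each remaining subproblem, delete from $H$ all edges that lie in none of its kept offers. Then move the edges of $H$ that lie in all of its kept offers to $F$, removing their endpoints from $H$.

\item \textbf{Split.} For each subproblem in which $x_j\in V(H)$, divide the edges incident to $x_j$ into two sets $E_1,E_2$ whose sizes differ by at most one. Replace the subproblem by $(F,H\setminus E_1)$ and $(F,H\setminus E_2)$.
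\end{enumerate}

After Step (2), every vertex of $H$ has degree at least two, and every edge lies in a kept offer. So both graphs created in Step (3) have a perfect matching. The members of different subproblems remain disjoint.

The first $\lceil\log n\rceil$ rounds of stage $j$ either move an edge at $x_j$ to $F$ or reduce the degree of $x_j$ to one. In the latter case, Step (2) of the last round moves its edge to $F$. Hence at the end of stage $j$ there are at most $k$ subproblems, and in each of them $F$ covers $x_1,\dots,x_j$. After stage $n$, we output the matchings $F$.

\paragraph{Runtime.} Consider a subproblem with $c$ kept offers after Step (2) in stage $j$. One of them is $F\cup M$, and each of the others has at most $h_j$ edges outside it. An edge of $M$ stays in $H$ only if some kept offer differs from $M$ at its left endpoint. So $H$ has at most $2ch_j$ edges. After Step (3), all graphs together have at most $4kh_j$ edges.

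By Lemma \ref{lem:sens}, the following round takes time $\tilde O(nkh_j+k)$. This includes sorting the matchings $M_e$ of each subproblem to remove repetitions. The sets $F$ are stored with their weights as linked lists with shared prefixes, so they are never copied. The very first round takes time $\tilde O(mn)$. In total, the runtime is
$$\tilde O\Big(mn+\sum_{j=1}^n nkh_j\Big)=\tilde O\Big(mn+kn^2\sum_{j=1}^n\frac1j\Big)=\tilde O(mn+kn^2).$$

\paragraph{Correctness.} Assume that the event of Claim \ref{clm:pivots} holds as well.

\begin{claim}\label{clm:survive}
At all times, every $M^*\in\mathcal M$ is a member of some subproblem.
\end{claim}
\begin{proof}
Step (3) only partitions members. So suppose that $M^*$ is a member of $(F,H)$ at the start of a round in stage $j$, and consider Steps (1) and (2).

For every $e\in M^*\setminus F$, both $F\cup M$ and $F\cup M_e$ weigh at most $w(M^*)$, so they belong to $\mathcal M$. They agree at $x_1,\dots,x_{j-1}$, because $F$ covers these vertices. By Claim \ref{clm:pivots}, $F\cup M_e$ is an offer.

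All offers are distinct matchings. At most $k$ of them belong to $\mathcal M$, and these are strictly lighter than the rest, so all of these are kept. Therefore the subproblem is not discarded, and no edge of $M^*\setminus F$ is deleted. An edge that lies in all kept offers is the only remaining edge at its endpoints, so it belongs to $M^*$. Thus $M^*$ is still a member after such edges are moved to $F$.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:matchings}}

With probability at least $1-2n^{-2}$, the events of Claims \ref{clm:isolate} and \ref{clm:pivots} both hold. The algorithm outputs at most $k$ perfect matchings, and by Claim \ref{clm:survive} they include all of $\mathcal M$. So the output is exactly $\mathcal M$, which is also a set of $k$ lightest perfect matchings under the original weights. The runtime was bounded above.

\end{document}
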